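\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Rigidity of mKdV and Gardner breathers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the generalized Korteweg-de Vries equations with analytic nonlinearity that have a continuum of small breathers. Single-bump breathers bifurcate from zero at uncountably many velocities if and only if the equation is the focusing mKdV or Gardner equation. The nonlinearity is not assumed to be generic, or close to an integrable one. The obstruction to breathers lies beyond all orders in the amplitude. We detect it by analytic continuation in the wave number, up to a point where the rescaled equation is integrable.
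\end{abstract}
\maketitle

\section{Introduction}

We study the existence of \emph{breathers} for the generalized Korteweg-de Vries (gKdV) equations
\begin{equation}\label{gKdV}
u_t+(u_{xx}+f(u))_x=0,\qquad f(u)=f_2u^2+f_3u^3+f_4u^4+\cdots,
\end{equation}
where $(t,x)\in\R^2$ and $f$ is real analytic near the origin. All these equations conserve mass and energy, and many have solitons. Those for which $f$ is a polynomial of degree at most three are completely integrable. They are the KdV equation ($f_3=0$), the mKdV equation ($f_2=0$) and the Gardner equation. The last two are called focusing when $f_3>0$.

\medskip

For $f(u)=u^3$, Wadati \cite{W1} found the solutions
\begin{equation}\label{mB}
2\sqrt2\,\partial_x\arctan\Big(\frac{\bt}{\al}\,\frac{\sin(\al(x+\delta t))}{\cosh(\bt(x+\ga t))}\Big),\qquad \delta=\al^2-3\bt^2,\quad \ga=3\al^2-\bt^2,
\end{equation}
with $\al,\bt>0$. They are localized in space, and periodic in time in a frame moving with velocity $-\ga$. As $\bt\to0$, \eqref{mB} becomes a wave packet of wave number $\al$, whose $H^2$ norm tends to zero and whose velocity tends to $-3\al^2$. Thus mKdV breathers bifurcate from zero at every negative velocity. The focusing Gardner equation has a similar family \cite{PG}.

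\medskip

Alejo and Mu\~noz proved that the breathers \eqref{mB} are orbitally stable in $H^2$ \cite{AM}, and later in $H^1$ \cite{AM2}. Gardner breathers are treated in \cite{Al}, and the role of breathers in the long time dynamics of mKdV in \cite{CL}. It is pointed out in \cite{AM} that breathers are known only for a few integrable models, and that perturbations of these models are expected to destroy them. This raises the question of which equations \eqref{gKdV} have such a family. Power series in the amplitude cannot answer it: whenever $f_3>0$, there are formal small breathers to all orders (Lemma \ref{formal}).

\medskip

The analogous question for nonlinear Klein-Gordon equations has a long history. Segur and Kruskal \cite{SK} argued by matched asymptotics that the formal breathers of the $\phi^4$ model emit exponentially small radiation. Birnir, McKean and Weinstein \cite{BMW} and Denzler \cite{D1,D2} showed that the sine-Gordon family does not survive small analytic deformations of the nonlinearity, other than rescalings. Kichenassamy \cite{Ki} singled out the sine-Gordon equation under the assumption that the formal series converges in a prescribed complex domain. Gomide, Guardia, Seara and Zeng \cite{GGSZ} proved that small single-bump breathers do not exist for an open and dense set of odd analytic nonlinearities. See also \cite{KMM,KM}. These results do not determine all the nonlinearities that have small breathers.

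\medskip

Less is known for \eqref{gKdV}. Mu\~noz and Ponce \cite{MP} used virial identities to exclude small breathers at rest for a class of nonlinearities. Following Martel and Merle \cite{MM}, Mu\~noz \cite{Mu} showed that elastic collisions of small solitons distinguish the integrable cases. On the other hand, recent simulations \cite{HRSY} show persistent breather-like waves for nonintegrable perturbations of mKdV.

\medskip

In this paper we obtain a classification among all analytic nonlinearities. As in \cite{GGSZ}, we consider breathers with one bump.

\begin{defn}\label{def}
A breather of velocity $v$ and period $T>0$ is a nonzero real solution $u\in C(\R;H^2(\R))$ of \eqref{gKdV} such that $u(t+T,x+vT)=u(t,x)$. It is single-bump if its envelope
\[
\mathcal E(y):=\Big(\frac1T\int_0^Tu^2(t,y+vt)\,dt\Big)^{1/2}
\]
is such that $\{\mathcal E>\frac12\sup\mathcal E\}$ is an interval.

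We denote by $\mathcal V(f)$ the set of $v\ne0$ for which there is a sequence of single-bump breathers $u_n$ with $\sup_t\|u_n(t)\|_{H^2}\to0$, whose velocities converge to $v$ and whose periods converge in $(0,\infty)$.
\end{defn}

\begin{thm}\label{MT}
The set $\mathcal V(f)$ is uncountable if and only if \eqref{gKdV} is the focusing mKdV or Gardner equation, that is, $f(u)=f_2u^2+f_3u^3$ with $f_3>0$.
\end{thm}

Theorem \ref{T1} describes $\mathcal V(f)$ more precisely. For instance, if $f(u)=u^3+\ve u^k$ with $k\ge4$ and any $\ve\neq0$, then $\mathcal V(f)$ has finitely many points in each bounded set. We assume no symmetry or rate of decay of the breathers, and no regular dependence on their parameters.

\medskip

The proof goes as follows. We first regard the space variable as the evolution variable, an approach used for wave equations in \cite{We,GS}. Two conserved fluxes show that a small single-bump breather of velocity close to $-3\al^2$ is a wave packet with a $\sech$ envelope. Next we move to a line passing near a complex pole of this envelope, where the radiation is no longer exponentially small. This idea comes from \cite{SK,GGSZ}. On that line we construct a solution which decays at both ends and has a jump $\Delta$ in the middle. The jump vanishes when there is a breather, and it has an asymptotic expansion in the amplitude.

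The coefficients of this expansion play the role of Stokes constants. They depend on all of $f$, and we do not compute them. We use instead that they are analytic in $\al$. When $\al\to0$, the rescaled equation tends to mKdV if $f_2=0$, and to KdV otherwise. In the second case there are no small real breathers for small $\al$, and the limit is reached through complex equations. At the limit, the first term $f_ku^k$ with $k\ge4$ contributes a Melnikov integral. That integral is not identically zero, because it has a pole at an imaginary value of $\bt/\al$. Analytic dependence of a Stokes constant on the nonlinearity is also the source of genericity in \cite{GGSZ}, and poles at imaginary amplitudes are the obstruction in \cite{Ki}. The additional point here is that the wave numbers of a \emph{single} equation trace out an analytic curve of nonlinearities which passes through an integrable one.

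\begin{rem}
The argument does not carry over to Klein-Gordon equations, for which Lorentz invariance makes all wave numbers equivalent.
\end{rem}

\begin{rem}
We do not know whether $\mathcal V(f)$ is empty for every nonintegrable $f$. Theorem \ref{MT} also does not exclude large breathers, or bound states of several distant small bumps whose radiation cancels. The single-bump hypothesis enters only through Proposition \ref{shape}.
\end{rem}

The paper is organized as follows. Section \ref{S2} sets up the spatial dynamics, and Section \ref{S3} determines the shape of small breathers. In Section \ref{S4} we construct and expand the jump $\Delta$. Section \ref{S5} studies it near the integrable equations. The theorem is proved in Section \ref{S6}.

\section{Spatial dynamics}\label{S2}

In this section we write the breather equation as an evolution in space. Here and in Section \ref{S3} we consider a sequence of breathers as in Definition \ref{def}, not necessarily single-bump. We omit the index and pass to subsequences freely. The symbol $o(1)$ refers to this sequence, and constants are uniform along it.

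\medskip

Set $\ga=-v$, $\omega=2\pi/T$, and write $u(t,x)=B(\tau,y)$ with $y=x+\ga t$, $\tau=-\omega t$. We denote by $\av{\cdot}$ the mean over a period, by a subscript $q$ the $q$-th Fourier coefficient, and by $\|\cdot\|$ the norm of the algebra $H^{2/3}$ of periodic functions. With $F:=f(B)$ and $W:=B_{yy}+\ga B+F$, the equation reads $W_y=\omega B_\tau$. Thus $\av W$ is constant and square integrable, so it vanishes. The vector $U:=(B,B_y,W)$ satisfies
\begin{equation}\label{sd}
U_y=(B_y,\;W-\ga B,\;\omega B_\tau)-(0,F,0).
\end{equation}
The phase space is $\mathcal X:=H^{2/3}\times H^{1/3}\times L^2_0$, where $L^2_0$ consists of functions of mean zero.

The linear part of \eqref{sd} has eigenvectors $e^{iq\tau}(1,i\ka,\ga-\ka^2)$ and eigenvalues $i\ka$, where
\[
\chi_q(\ka):=\ka^3-\ga\ka+q\omega=0,\qquad (q,\ka)\ne(0,0).
\]
Since $\ga\neq0$, a multiple root occurs exactly when $\ga>0$ and $|q|\omega=2(\ga/3)^{3/2}$. If the limiting values of $\ga,\omega$ satisfy this relation for $q=\pm n$, we call the sequence \emph{resonant}, and we call \emph{slow} the coalescing roots of $\chi_{\pm n}$. All other roots are called \emph{elliptic} if real, and \emph{hyperbolic} if not. For large $|q|$ the roots are asymptotic to the cube roots of $-q\omega$. Hence there is $\nu>0$ such that
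\begin{equation}\label{roots}
|\chi_q'(\ka)|\asymp(1+|q|)^{2/3}\ \text{ if $\ka$ is not slow},\qquad |\im\ka|\ge\nu(1+|q|)^{1/3}\ \text{ if $\ka$ is hyperbolic}.
\end{equation}
Let $h=(h_{q,\ka})=(h_e,h_h)$ be the coordinates of $U$ along the elliptic and hyperbolic eigenvectors. The norm $\|h\|^2:=\sum(1+|q|)^{4/3}|h_{q,\ka}|^2$ is equivalent to that of $\mathcal X$ on this subspace, and
\begin{equation}\label{hq}
\partial_yh_{q,\ka}=i\ka h_{q,\ka}+\frac{i\ka}{\chi_q'(\ka)}F_q .
\end{equation}

\begin{lem}\label{small}
The function $U$ is continuous with values in $\mathcal X$, tends to zero at infinity, and satisfies $\sup_y\|U\|_{\mathcal X}=o(1)$. Moreover,
\begin{equation}\label{hyp}
\|h_h(y)\|\le C\int_\R e^{-\nu|y-y'|}\|F(y')\|\,dy'.
\end{equation}
\end{lem}

\begin{proof}
The norms of $B$ in $L^2_\tau H^2_y$ and of $B_\tau$ in $L^2_\tau H^{-1}_y$ are $o(1)$. By interpolation, so is the norm of $B$ in $L^2_yH^{2/3}_\tau$. As $B$ is uniformly small, $\|F\|\le C\|B\|_{L^\infty_\tau}\|B\|\le C\|B\|^2$. Therefore $\int\|F\|\,dy=o(1)$.

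By \eqref{sd}, each $U_q$ is $o(1)$ in $H^1_y$. This settles the slow components, and shows that each $h_{q,\ka}$ tends to zero at infinity. Now solve \eqref{hq} from $-\infty$ if $\im\ka>0$, and from $+\infty$ otherwise. The claims follow from \eqref{roots} and Minkowski's inequality.
\end{proof}

Let $V'=f$, $V(0)=0$, and consider the averaged fluxes
\[
I_1:=\av{BW-\tfrac12B_y^2-\tfrac\ga2B^2-V(B)},\qquad I_2:=\av{\tfrac12W^2-\omega B_\tau B_y}.
\]
They are continuous near the origin of $\mathcal X$. Their $y$-derivatives vanish by \eqref{sd}, the computation being justified by Fourier truncation. By Lemma \ref{small}, $I_1=I_2=0$. Thus the quadratic part $Q$ of $I_2-\frac{2\ga}3I_1$ satisfies
\begin{equation}\label{flux}
Q(U)=-\tfrac{2\ga}3\av{V(B)}.
\end{equation}
The quadratic parts of $I_1$ and $I_2$ are invariant under the linear flow and under shifts of $\tau$. For their Hermitian extensions, the modes $(q,\ka)$ and $(q',\ka')$ are therefore orthogonal unless $q'=q$ and $\ka'=\bar\ka$. On an elliptic eigenvector the two forms take the values $\frac12(\ga-3\ka^2)$ and $\frac12(\ga-3\ka^2)(\ga-\ka^2)$, so that $Q=\frac16\chi_q'(\ka)^2$. Consequently
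\begin{equation}\label{coer}
Q(h_e)\ge C^{-1}\|h_e\|^2,\qquad |Q(h_h)|\le C\|h_h\|^2 .
\end{equation}

\begin{lem}\label{res}
The sequence is resonant. In particular, its limiting velocity is negative.
\end{lem}

\begin{proof}
Otherwise there are no slow modes, and \eqref{flux}, \eqref{coer} give $\|U\|_{\mathcal X}\le C\|h_h\|$. By \eqref{hyp}, $\sup\|U\|_{\mathcal X}\le C\sup\|U\|_{\mathcal X}^2$. Hence $U=0$, a contradiction.
\end{proof}

Replace $\omega$ by $n\omega$, so that $B$ has period $2\pi n$, the index $q$ runs over $\frac1n\Z$, and the slow modes have $q=\pm1$. Then
\[
\chi_1(\ka)=(\ka+2\al)\big((\ka-\al)^2+\mu\big),\qquad \al>0,\quad\mu\in\R,
\]
where $\mu\to0$ and $-3\al^2$ tends to the limiting velocity. Write $u(t,x)=\la\tilde u(\al^3t,\al x)$, with $\la=1$ for the moment, and keep the same notation for all rescaled quantities except $\al$ and $f$. The nonlinearity and the parameters become
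\begin{equation}\label{scal}
\tilde f(u)=\frac{f(\la u)}{\al^2\la}=\sum_{j\ge2}\tilde f_ju^j,\qquad \ga=3-\mu,\qquad\omega=2(1+\mu).
\end{equation}
From now on we use $\theta:=\tau+y$ as the periodic variable, and a prime means $\partial_y$ at fixed $\theta$. Thus $\partial_x=\partial_y+\partial_\theta$, and the $q$-th Fourier coefficients are multiplied by $e^{-iqy}$.

Let $A=a_+e^{i\theta}+a_-e^{-i\theta}$ be the first entry of the slow component of $U$, and let $b_\pm$ be the derivatives of $a_\pm$ under the linear flow. The partial fraction decomposition
\[
\frac{1+\xi}{\chi_1(1+\xi)}=\frac{e_0+e_1\xi}{\xi^2+\mu}-\frac{e_1}{\xi+3},\qquad e_0=\frac{3+\mu}{9+\mu},\quad e_1=\frac2{9+\mu},
\]
shows that \eqref{sd} is equivalent to
\begin{equation}\label{sys}
a_\pm'=b_\pm\pm ie_1F_{\pm1},\qquad b_\pm'=\mu a_\pm-e_0F_{\pm1},\qquad h'=i\Xi h+i\mathcal RF,\qquad F=\tilde f(A+\Pi h).
\end{equation}
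Here $\Pi h=\sum h_{q,\ka}e^{iq\theta}$, $(\mathcal RF)_{q,\ka}=\ka F_q/\chi_q'(\ka)$, and $\Xi$ is multiplication by $\ka-q$. Since $\chi_q(q)=q^3-q$ when $\mu=0$, the operator $\Xi$ has a bounded inverse.

We remove the quadratic forcing by setting $\tilde h:=h+\tilde f_2\Xi^{-1}\mathcal RA^2$. Then
\begin{equation}\label{ht}
\tilde h'=i\Xi\tilde h+i\mathcal R(F-\tilde f_2A^2)+2\tilde f_2\Xi^{-1}\mathcal R(AA').
\end{equation}
On the modes $q=0$ and $q=\pm2$, the operator $-\Pi\Xi^{-1}\mathcal R$ is multiplication by the value of $\ka/\chi_q(\ka)$ at $\ka=q$. These values are $-\frac13+O(\mu)$ and $\frac13+O(\mu)$. It follows that
\begin{equation}\label{F1}
F_{\pm1}=3g\,a_\pm^2a_\mp+2\tilde f_2(A\,\Pi\tilde h)_{\pm1}+O\big(|\mu||a|^3+|a|^4+\|\tilde h\|^2\big),
\end{equation}
where
\begin{equation}\label{g}
g:=\tilde f_3-\tfrac29\tilde f_2^2=\la^2\al^{-4}\big(f_3\al^2-\tfrac29f_2^2\big).
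\end{equation}

For real solutions we write $a=a_+=\bar a_-$ and $b=b_+=\bar b_-$. When $\mu=0$, the slow component of $U$ is $(a,\,ia+b,\,2a+2ib)e^{i\theta}$ plus its conjugate. On this vector the quadratic parts of $I_1,I_2$ equal $-6\im(\bar ab)-|b|^2$ and $-12\im(\bar ab)+4|b|^2$. Hence on the slow subspace
\begin{equation}\label{Qs}
Q=6|b|^2+O\big(|\mu|(|a|^2+|b|^2)\big).
\end{equation}

\section{Shape of small breathers}\label{S3}

We now show that the slow amplitude is close to a soliton of the cubic Schr\"odinger equation. Results of this kind for Klein-Gordon equations are in \cite{GGSZ,KM}. When $f_3>0$ we put
\[
v_*:=-\frac{2f_2^2}{3f_3}.
\]

\begin{prop}\label{sign}
One has $f_3>0$, and the limiting velocity is at most $v_*$. If it is less than $v_*$, then
\[
\mu>0,\qquad \sup|a|\asymp\mu^{1/2},\qquad |b|+\|h\|\le C\mu^{1/2}|a|.
\]
\end{prop}

\begin{proof}
Let $\ell=1$ if $(f_2,f_3)\ne(0,0)$, and $\ell=2$ otherwise. Set $r:=\sup|a|$ and $\ve:=|\mu|^{1/2}+r^\ell$. Odd powers of $A$ have mean zero, so
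\[
|\av{V(B)}|\le C\big(|a|^{2\ell+2}+|a|^{\ell+1}\|h\|\big)+o(1)\|h\|^2 .
\]
Together with \eqref{flux}, \eqref{coer} and \eqref{Qs}, this gives $|b|+\|h_e\|\le C(\ve|a|+\|h_h\|)$. We also have $\|F\|\le C\ve|a|+o(1)\|h\|$.

Fix $y_0$, and let $\Lambda:=\sup_ye^{-\nu|y-y_0|/2}|a(y)|$. Using \eqref{hyp} in the same weighted supremum norm, we find
\[
(|a'|+|b|+\|h\|)(y)\le C\ve \Lambda e^{\nu|y-y_0|/2}.
\]
Integration of $a'$ yields $\Lambda\le|a(y_0)|+C\ve \Lambda$. As $y_0$ is arbitrary, we obtain the first bound in
\begin{equation}\label{pt}
|a'|+|b|+\|h\|\le C\ve|a|,\qquad |\im(\bar ab)|\le C\ve^2|a|^2 .
\end{equation}
The second follows from the first and $I_1=0$. In particular $r>0$.

Consider $w(X):=a(y_0+X/\ve)/r$, for any sequence of points $y_0$. We claim that a subsequence converges in $C^1_{loc}$ to a solution of
\begin{equation}\label{lim}
w_{XX}=\hat\mu w-\hat g|w|^2w,\qquad \hat\mu=\lim\mu/\ve^2 .
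\end{equation}
Suppose $\ell=1$. Then $\tilde h/(r\ve)$ is bounded, and \eqref{ht} reads $\ve\partial_X\tilde h=i\Xi\tilde h+O(r\ve^2)$. So each component of $\tilde h/(r\ve)$ tends weakly to zero. Now \eqref{sys} and \eqref{F1} give \eqref{lim} with $\hat g=\lim gr^2/\ve^2$.

Suppose $\ell=2$. By \eqref{pt}, $r^2/\ve\le C\int|a|^2=o(1)$. Hence $F_1=O(r^5+r^4\ve)=o(r\ve^2)$, and \eqref{lim} holds with $\hat g=0$, $\hat\mu=\pm1$.

By \eqref{pt}, every limit satisfies $|w|\le1$, $|w_X|\le C|w|$ and $\im(\bar ww_X)=0$. A nonzero limit is therefore positive, up to a constant phase. By choosing $y_0$ we can give $w(0)$ any value in $(0,1]$.

If $\hat\mu=\hat g=0$, then $\ell=1$ and $g\to0$. By \eqref{g} this means that $f_3>0$ and the limiting velocity is $v_*$. Assume instead $(\hat\mu,\hat g)\neq(0,0)$. If $\hat\mu\hat g\le0$, a positive solution of \eqref{lim} is strictly convex or strictly concave, and cannot be bounded on $\R$. If $\hat\mu,\hat g<0$, the only bounded positive solution is a single constant, which contradicts the freedom in $w(0)$. So $\hat\mu,\hat g>0$. The conclusions follow from \eqref{g} and \eqref{pt}.
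\end{proof}

When the limiting velocity is less than $v_*$, we choose the real number $\la$ in \eqref{scal} so that $g=2$, and we write
\[
\mu=\bt^2,\quad\bt>0,\qquad S:=\bt\sech(\bt y),\qquad Y:=\bt\tanh(\bt y).
\]

\begin{prop}\label{shape}
Assume that the limiting velocity is less than $v_*$ and that the breathers are single-bump. After translations in $y$ and $\theta$,
\begin{equation}\label{sh1}
|a|\le CS,\qquad |b|+\|\tilde h\|\le C\bt S,
\end{equation}
and there are numbers $a^{\pm\infty}=2\bt(1+o(1))$ such that
\begin{equation}\label{sh2}
|a(y)-a^{\pm\infty}e^{-\bt|y|}|\le C\bt e^{-2\bt|y|},\qquad \pm y\ge0 .
\end{equation}
\end{prop}

\begin{proof}
Put $X=\bt y$. Up to a phase, every nonzero limit of translates of $a/\bt$ is a bounded positive solution of $w_{XX}=w-2w^3$. Such a solution is a translate of $\sech$, or it is periodic (possibly constant) with maximum in $[2^{-1/2},1)$.

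Center at the last point where $|a|=\bt/2$. The limit is at most $\frac12$ on a half-line, so it is a translate of $\sech$. After translating again, $a/\bt\to\sech X$ locally uniformly. Also $\sup|a|/\bt\to1$, since no limit exceeds $1$.

The envelope equals $\sqrt2|a|(1+o(1))$. The interval $\{\mathcal E>\frac12\sup\mathcal E\}$ thus contains $X=0$ but not $X=\pm2$. Hence $|a|\le(\frac12+o(1))\bt$ for $|X|\ge2$. Every limit of translates going to infinity is then bounded by $\frac12$, and so it is zero. This proves that $a/\bt\to\sech X$ uniformly on $\R$.

Finally $F_1=O(\bt|a|^2)$. So $\mathbf w=(a/\bt,b/\bt^2)$ satisfies $\mathbf w_X=(\mathbf w_2,\mathbf w_1)+O(|\mathbf w|^2)$, and it is uniformly small for large $|X|$. Variation of constants at this saddle point gives $\mathbf w=O(e^{-|X|})$, and then \eqref{sh2}. The asymptotic value of $a^{\pm\infty}$ follows by comparing \eqref{sh2} with $\sech X$.
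\end{proof}

\section{The splitting function}\label{S4}

The aim of this section is to derive a necessary condition for the existence of small breathers which is holomorphic in the nonlinearity. Suppose that $f$ is not a polynomial of degree at most three, and write
\begin{equation}\label{Phi}
f(u)=f_2u^2+f_3u^3+u^k\Phi(u),\qquad k\ge4,\quad\Phi(0)\ne0 .
\end{equation}
The rescaled nonlinearities with $g=2$ belong to the family
\begin{equation}\label{fP}
f_P(u):=3cu^2+2(1+c^2)u^3+\sigma u^k\Phi(\la u),\qquad P=(c,\sigma,\la).
\end{equation}
We let $P$ range over an arbitrary bounded polydisc $\mathcal P\subset\C^3$ centered at the origin. Solutions are now complex valued, and $a=(a_+,a_-)$, $b=(b_+,b_-)$. Except in the proof of Proposition \ref{nec}, functions are $2\pi$-periodic in $\theta$.

With $Z=(a,b,\tilde h)$, equations \eqref{sys} and \eqref{ht} take the form
\begin{equation}\label{Z}
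Z'=\mathcal LZ+\mathcal N(Z),\qquad \mathcal LZ=(b,\mu a,i\Xi\tilde h).
\end{equation}
The map $\mathcal N$ is holomorphic in $(Z,P,\mu)$ for small $Z$ and $\mu$. It vanishes to second order at $Z=0$, and each of its quadratic terms contains a factor $b$ or $\tilde h$. Set $|Z|_\rho:=\rho|a|+|b|+\|\tilde h\|$ and $|Z|:=|Z|_1$. For $0<S_*\le\rho$ small, it follows that
\begin{equation}\label{lip}
|\mathcal N(Z_1)-\mathcal N(Z_2)|\le C(C_0)\,S_*|Z_1-Z_2|_\rho\qquad\text{if }\ |Z_1|_\rho,|Z_2|_\rho\le C_0\rho S_* .
\end{equation}

We first construct a formal solution, as Kichenassamy \cite{Ki} did for wave equations. We have
\[
S'=-SY,\qquad Y'=S^2,\qquad \mu=S^2+Y^2,
\]
so \eqref{sys} makes sense for formal power series in $(S,Y)$.

\begin{lem}\label{formal}
System \eqref{sys} has a unique formal solution for which $u=A+\Pi h$ is a power series in $(S,Y)$ with the following properties: its coefficients are trigonometric polynomials, it starts with $2S\cos\theta$, it is divisible by $S$, and it is invariant under
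\[
(S,Y,\theta)\mapsto(-S,Y,\theta+\pi)\qquad\text{and}\qquad(S,Y,\theta)\mapsto(S,-Y,-\theta).
\]
The coefficients are holomorphic in $P$, and real for real $P$.
\end{lem}

\begin{proof}
Differentiation raises the degree by one, so $h=(-i\partial_y-\Xi)^{-1}\mathcal RF$ is defined by a geometric series. As $F$ is at least quadratic, this determines $h$ degree by degree in terms of $a$. Both symmetries are preserved, and $h$ is divisible by $S^2$.

It remains to solve $a_\pm''-\mu a_\pm=-e_0F_{\pm1}\pm ie_1F_{\pm1}'$. By \eqref{F1}, the part of degree three is $S''=\mu S-2S^3$, which holds. For $j\ge2$, write the part of degree $j$ of $a_\pm$ as $p\pm i\tilde p$. Both $p$ and $\tilde p$ must be odd in $S$, with $p$ even and $\tilde p$ odd in $Y$. The equation in degree $j+2$ prescribes
\[
L_+p:=p''-\mu p+6S^2p\qquad\text{and}\qquad L_-\tilde p:=\tilde p''-\mu\tilde p+2S^2\tilde p
\]
in terms of lower degrees. The prescribed polynomials have the parities of $p$ and $\tilde p$. They are divisible by $S^2$, hence by $S^3$. Now
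\begin{align*}
L_+S^m&=(m^2-1)\mu S^m+\big(6-m(m+1)\big)S^{m+2},\\
L_-(YS^m)&=(m^2-1)\mu YS^m+\big(2-(m+1)(m+2)\big)YS^{m+2}.
\end{align*}
The last coefficients are nonzero for odd $m\ge1$, and the first ones vanish for $m=1$. Eliminating from the highest power of $S$ downwards gives unique real-linear formulas for $p$ and $\tilde p$.
\end{proof}

Let $Z^N$ be the truncation of this solution at degree $N+1$ in $a,\tilde h$, and at degree $N+2$ in $b$. Modulo $S^2$ we have $\tilde h^N=0$, $b^N=(a^N)'$ and $(a^N)''=\mu a^N$. Hence the residual is a convergent series divisible by $S^2$, and
\begin{equation}\label{resid}
E^N:=(Z^N)'-\mathcal LZ^N-\mathcal N(Z^N)=O\big(|S|^2(|S|+|Y|)^N\big).
\end{equation}

\medskip

We now correct $Z^N$ on horizontal lines $y=s+y_0$, $s\in\R$, with
\[
y_0\in\mathcal D:=\Big\{|\re y_0|<1,\ |\im y_0|<\frac\pi{2\bt}-R+1\Big\}.
\]
Here $R$ is a large constant and $\bt$ is small. Given a function $G(s)$, we define a solution $\mathcal GG$ of $\zeta'=\mathcal L\zeta+G$ for $s\ne0$ as follows. Its slow and elliptic components are obtained by variation of constants from $+\infty$ when $s>0$, and from $-\infty$ when $s<0$. Its hyperbolic component is the solution bounded on $\R$.

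For $d=(d^+,d^-)\in\C^2\times\C^2$, let $\zeta_d:=(d^\pm,\mp\bt d^\pm,0)e^{\mp\bt y}$ on $\pm s>0$. We consider
\begin{equation}\label{fix}
\zeta=\zeta_d+\mathcal G\big(\mathcal N(Z^N+\zeta)-\mathcal N(Z^N)-E^N\big).
\end{equation}
If \eqref{fix} holds, then $Z^N+\zeta$ solves \eqref{Z} for $s\ne0$. Conversely, let $Z$ be a solution of \eqref{Z} on the whole line which is $O(e^{-\bt|s|})$. Then $Z-Z^N$ satisfies \eqref{fix}, where $d^\pm$ is the coefficient of $e^{\mp\bt y}$ in $a-a^N$ at $\pm\infty$.

We use the weights
\[
S_*(s):=\frac{\bt}{\big(\sinh^2(\bt s)+\cos^2(\bt\im y_0)\big)^{1/2}},\qquad \rho:=\bt+S_* .
\]
They are even and decreasing in $|s|$, with logarithmic derivatives $O(\rho)$. Moreover,
\begin{equation}\label{wts}
|S|\asymp S_*\asymp\rho e^{-\bt|s|},\qquad |Y|\le C\rho\le \frac{C'}R,\qquad \int_{|s|}^\infty S_*=\log\frac{\rho}\bt+O(1).
\end{equation}

\begin{lem}\label{FP}
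There is $K_0\ge2$, depending only on $\Phi$, $k$ and $\mathcal P$, with the following property. Let $K\ge K_0$ be an integer and $N=3K+3$. Take $R$ large, and then $\bt$ small. For $P\in\mathcal P$, $y_0\in\mathcal D$ and $|d|\le\bt^K$, equation \eqref{fix} has a unique solution with $|\zeta|_\rho\le\rho S_*$. It is holomorphic in $(P,y_0)$ and satisfies $|\zeta|_\rho\le C\rho^KS_*$.
\end{lem}

\begin{proof}
The slow propagator involves $\cosh(\bt(s'-s))$ and $\bt^{\pm1}\sinh(\bt(s'-s))$, and the elliptic one is unitary. Since $\min(|s'|,1/\bt)\le C/\rho(s')$, we have for $s>0$
\begin{equation}\label{Gest}
|\mathcal GG(s)|_\rho\le C\int_s^\infty\frac{\rho(s)}{\rho(s')}e^{\bt(s'-s)}|G(s')|\,ds'+C\int_\R e^{-\nu|s-s'|}|G(s')|\,ds',
\end{equation}
and similarly for $s<0$. Let
\[
w_K(s):=\bt^K\rho\, e^{-\bt|s|}\exp\Big(K\int_{|s|}^\infty S_*\Big).
\]
By \eqref{wts}, $w_K\asymp\rho^KS_*$, with constants depending on $K$. If $|G|\le S_*w_K$, the first integral in \eqref{Gest} is at most $w_K/K$. The second is at most $C\rho\, w_K$ when $R$ is large, because the weights vary slowly.

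For small $\rho$ we have $|Z^N|_\rho\le C\rho S_*$, with $C$ independent of $N$. By \eqref{lip}, on the set $|\zeta|_\rho\le\rho S_*$ the right side of \eqref{fix} has Lipschitz constant $C(K^{-1}+\sup\rho)$ in the norm $\sup|\zeta|_\rho/w_K$. This is less than $\frac12$ if $K_0$ and $R$ are large.

By \eqref{resid} and $|d|\le\bt^K$, the image of $0$ has norm at most a constant $C_K$. The ball of radius $2C_K$ lies in the above set when $R$ is large, so the contraction principle applies. The Picard iterates are holomorphic in $(P,y_0)$ and converge locally uniformly.
\end{proof}

The \emph{splitting function} is the jump on the line at distance $R$ from a pole of $S$:
\[
\Delta(P,\bt,d):=\zeta(0^+)-\zeta(0^-)\qquad\text{for}\qquad y_0=-\frac{i\pi}{2\bt}+iR .
\]
On this line, with $z=s+iR$,
\begin{equation}\label{inner}
S=\frac{i\bt}{\sinh(\bt z)},\qquad Y=\bt\coth(\bt z).
\end{equation}

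\begin{lem}\label{exp}
Let $J\ge0$ be an integer. If $K$ and then $R$ are large enough, there are vector valued holomorphic functions $\Delta_0,\dots,\Delta_J$ on $\mathcal P$ such that
\[
\Delta(P,\bt,d)=\sum_{j=0}^J\Delta_j(P)\bt^j+O(\bt^{J+1})\qquad\text{as }\bt\to0^+,
\]
uniformly for $P\in\mathcal P$ and $|d|\le\bt^K$.
\end{lem}

\begin{proof}
\emph{Step 1. Truncation.} Let $L\ge R$, and allow $\bt$ to be complex with $|\bt|\le1/L$. For $|s|\le L$, the functions \eqref{inner} are holomorphic in $\bt$. They are bounded by $C(R+|s|)^{-1}$, which we use in place of both $S_*$ and $\rho$. Consider \eqref{fix} on $[-L,L]$, with $d=0$ and all integrals restricted to this interval.

The roots that are not slow are holomorphic in $\mu$, and they move by $O(|\bt|^2(1+|q|)^{1/3})$. To absorb the resulting growth of the elliptic propagator, we insert the Fourier weight $\exp(|\bt||s||q|^{1/3})$ in the norms at the point $s$. This weight is submultiplicative in $q$, and it is bounded on the finitely many modes of $Z^N$. The elliptic modes are integrated towards smaller $|s|$, so their propagator is bounded in these norms. The hyperbolic propagator still decays exponentially, by \eqref{roots}.

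Thus \eqref{Gest} holds on $[-L,L]$ without the factor $e^{\bt(s'-s)}$. After increasing $K_0$ if necessary, the truncated equation is a contraction for each weight $(R+|s|)^{-K'-1}$ with $K_0\le K'\le K$. Its solution satisfies $|\zeta|_\rho\le C(R+|s|)^{-K-1}$, and its jump $\Delta^L$ is holomorphic in $(P,\bt)$.

\emph{Step 2. Comparison.} Let $\zeta^*$ be the solution on $[-2L,2L]$, where $|\bt|\le1/(2L)$. Alternatively, let it be the solution of Lemma \ref{FP}, where $0<\bt\le1/L$; in that case the Fourier weight is not needed. On $[-L,L]$, the function $\zeta^*$ satisfies the truncated equation with an added free solution, which is determined by $\zeta^*(\pm L)$. Since $|\zeta^*(\pm L)|_\rho\le CL^{-K-1}$, the added term is at most
\[
C\frac{L}{R+|s|}L^{-K-1}\le C'L^{K_0-K}(R+|s|)^{-K_0-1}.
\]
By the contraction estimate with $K'=K_0$, the jump of $\zeta^*$ differs from $\Delta^L$ by $O(L^{K_0-K})$. We take $K\ge K_0+J+2$.

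\emph{Step 3. Expansion.} Put $L_m=2^mR$, $D_0=\Delta^{L_0}$ and $D_m=\Delta^{L_m}-\Delta^{L_{m-1}}$ for $m\ge1$. Then $D_m$ is holomorphic and $O(L_m^{-J-2})$ on the disc $|\bt|<1/L_m$. Its Taylor coefficients satisfy $|D_{m,j}|\le CL_m^{j-J-2}$. For $j\le J$ we may therefore define $\Delta_j:=\sum_mD_{m,j}$.

Given $\bt>0$, choose $m_*$ with $\frac14<\bt L_{m_*}\le\frac12$. Then
\[
\Big|\Delta-\sum_{j\le J}\Delta_j\bt^j\Big|\le CL_{m_*}^{-J-2}+C\sum_{m\le m_*}\frac{(\bt L_m)^{J+1}}{L_m^{J+2}}+C\sum_{j\le J}\sum_{m>m_*}\bt^jL_m^{j-J-2}\le C'\bt^{J+1}.\qedhere
\]
\end{proof}

\begin{prop}\label{nec}
Consider a sequence of breathers as in Proposition \ref{shape}, whose rescaled nonlinearities are $f_P$ with real $P\in\mathcal P$. Then along this sequence
\begin{equation}\label{necc}
\sum_{j=0}^J\Delta_j(P)\bt^j=O(\bt^{J+1}).
\end{equation}
\end{prop}

\begin{proof}
On the real axis we work with functions of period $2\pi n$, and constants may depend on the sequence. Let $\zeta=Z-Z^N$, where $Z$ represents the breather. By \eqref{sh1}, $|\zeta|_\bt\le C\bt S$. The function $a^N_+$ also satisfies \eqref{sh2}, with coefficients $2\bt(1+O(\bt))$. After shifting $\bt y$ and $\theta$ by $o(1)$, we may thus assume that $d^+=0$.

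Next we estimate $d^-$. Integrate the slow and elliptic components from $+\infty$ along the whole real axis. By \eqref{lip} and \eqref{resid},
\[
|\zeta(y)|_\bt\le C\int_y^\infty e^{\bt(y'-y)}G(y')\,dy'+C\int_\R e^{-\nu|y-y'|}G(y')\,dy',\qquad G:=S|\zeta|_\bt+\bt^NS^2 .
\]
Use the supremum norm with weight $e^{-\bt y}\exp(K_1\int_y^\infty S)$, in which $\zeta$ is finite. The terms containing $\zeta$ come with a factor $C(K_1^{-1}+\bt)$, and are absorbed if $K_1$ is large. Hence $|a-a^N|\le C\bt^Ne^{-\bt y}$ on $\R$. Comparing with \eqref{sh2} for $y<0$, we get
\[
|d^-|\le C\big(\bt^Ne^{-2\bt y}+\bt e^{\bt y}\big).
\]
The choice $e^{\bt y}=\bt^{N/3}$ gives $|d^-|\le C\bt^{K+1}\le\bt^K$.

For real $y_0\in(-1,1)$, the function $s\mapsto\zeta(s+y_0)$ solves \eqref{fix} with this $d$. It coincides with the solution of Lemma \ref{FP}. Indeed, both are $O(\bt S)$ in $|\cdot|_\bt$, and on such a set \eqref{fix} is a contraction for the weight $w_{K_1}$, when $K_1$ is large and $\bt$ is small. So the solution of Lemma \ref{FP} has no jump at $s=0$ when $y_0$ is real. The jump is holomorphic in $y_0$, and therefore vanishes throughout $\mathcal D$. Thus $\Delta(P,\bt,d)=0$, and Lemma \ref{exp} gives \eqref{necc}.
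\end{proof}

\section{The integrable equations}\label{S5}

In this section we show that the $\Delta_j$ vanish for $\sigma=0$, and that one of them has a nonzero derivative in $\sigma$ at the KdV or mKdV equation.

We use the classical two-soliton formulas \cite{Hi,GGKM,W2}. They are algebraic identities, valid for complex parameters. Let $E_j$ be constant multiples of $e^{p_jx-p_j^3t}$, and
\[
\Gamma(E_1,E_2):=1+E_1+E_2+\Big(\frac{p_1-p_2}{p_1+p_2}\Big)^2E_1E_2 .
\]
\begin{enumerate}
\item[(a)] The function $\hat u=2\partial_x^2\log\Gamma(E_1,E_2)$ solves \eqref{gKdV} with $f(u)=3u^2$.
\item[(b)] The squared Jost function
\[
\psi:=e^{i(\ka x+\ka^3t)}\,\frac{\Gamma(m_1E_1,m_2E_2)^2}{\Gamma(E_1,E_2)^2},\qquad m_j:=\frac{i\ka-p_j}{i\ka+p_j},
\]
solves $\psi_t+\psi_{xxx}+6\hat u\psi_x=0$.
\item[(c)] With $\Gamma_\pm:=\Gamma\big((c\pm i\eta p_1)E_1,(c\pm i\eta p_2)E_2\big)$, the function $(i\eta)^{-1}\partial_x\log(\Gamma_+/\Gamma_-)$ solves \eqref{gKdV} with $f(u)=3cu^2+2\eta^2u^3$.
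\end{enumerate}

The next lemma records what we need about the known Gardner breathers \cite{PG,Al}.

\begin{lem}\label{Gardner}
Let $f(u)=f_2u^2+f_3u^3$ and $9f_3\al^2>2f_2^2$. For every small $\bt>0$ there is a single-bump breather of velocity $\bt^2-3\al^2$, period $\pi/(\al^3+\al\bt^2)$, and $H^2$ norm $O(\bt^{1/2})$.
\end{lem}

\begin{proof}
In (c) take $c=f_2/3$, $\eta=\sqrt{f_3/2}$, $p_{1,2}=\bt\pm i\al$ and $E_{1,2}=\bt e^{X\pm i\theta}$. Here $X=\bt(x+\ga t)$ and $\theta=\al(x+\delta t)$, with $\ga,\delta$ as in \eqref{mB}. Then $\Gamma_-=\bar\Gamma_+$, and with $D:=\al^2(\eta^2\al^2-c^2)>0$,
\[
\Gamma_+=1+(D+O(\bt))e^{2X}+2\bt e^X\big(c\cos\theta-i\eta\al\sin\theta+O(\bt)\big).
\]
The solution is therefore real and smooth. It equals
\[
-\frac{4\al^2\bt e^X\cos\theta}{1+De^{2X}}+O(\bt^2e^{-|X|}),
\]
and the derivatives of the error in $(X,\theta)$ obey the same bound. All the claims follow.
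\end{proof}

\begin{cor}\label{zero}
For $0\le j\le J$, one has $\Delta_j(c,0,\la)=0$.
\end{cor}

\begin{proof}
The nonlinearity $f_{(c,0,\la)}$ does not depend on $\la$. For real $c$, Lemma \ref{Gardner} applies to it with $\al=1$. So \eqref{necc} holds with $P$ fixed and $\bt\to0$, and all its coefficients vanish. Complex $c$ follow by analytic continuation.
\end{proof}

Let $P_0$ be either $(-i,0,0)$ or $(0,0,0)$. Then $f_{P_0}(u)=-3iu^2$ or $f_{P_0}(u)=2u^3$, and we speak of the KdV and mKdV cases. Put $\theta_0=0$ in the first case and $\theta_0=\pi/2$ in the second. In the variables $(y,\theta)$ of \eqref{scal}, take $p_{1,2}=\bt\pm i$ and $E_{1,2}=i\bt e^{\bt y\pm i(\theta-\theta_0)}$. Then
\[
\Gamma(E_1,E_2)=(1+e^{2\bt y})\big(1+iS\cos(\theta-\theta_0)\big).
\]
Define
\begin{equation}\label{u0}
\begin{aligned}
u^0&:=i\hat u=2iS^2+2i\partial_x^2\log(1+iS\cos\theta),&\quad\varphi&:=\psi&&\text{(KdV)},\\
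u^0&:=2\partial_x\arctan(S\sin\theta),&\quad\varphi&:=(\partial_x+2iu^0)\psi&&\text{(mKdV)}.
\end{aligned}
\end{equation}
In both cases $u^0$ solves \eqref{gKdV} with $f=f_{P_0}$, and $\varphi$ solves the adjoint linearized equation
\begin{equation}\label{adj}
\varphi_t+\varphi_{xxx}+f_{P_0}'(u^0)\varphi_x=0 .
\end{equation}
For KdV this is (b). For mKdV, $\hat u=iu^0_x+(u^0)^2$ is the Miura transform \cite{Mi} of $u^0$. The operator $\partial_x-2iu^0$ thus intertwines the two linearized equations, and \eqref{adj} follows from (b) by taking adjoints.

We choose the following elliptic root:
\[
(q,\ka)=\big(0,-\sqrt{3-\bt^2}\big)\ \text{ if $k$ is even},\qquad (q,\ka)=(1,-2)\ \text{ if $k$ is odd}.
\]
With $\xi:=\ka-q<0$, the relation $\chi_q(\ka)=0$ gives $\ka x+\ka^3t=q\theta+\xi y$. The Melnikov integral is
\[
M(\bt):=\int_\R\av{(u^0)^k\varphi_x}\,dy,\qquad 0<\bt<1 .
\]

\begin{lem}\label{Mel}
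There is a function $m\not\equiv0$, holomorphic near $\bt=0$, such that for small $\bt>0$,
\begin{equation}\label{Mm}
\big(1-(-1)^qe^{\pi\xi/\bt}\big)M(\bt)=e^{\pi\xi/(2\bt)}m(\bt).
\end{equation}
\end{lem}

\begin{proof}
We have
\begin{equation}\label{ratio}
\frac{\Gamma(m_1E_1,m_2E_2)}{\Gamma(E_1,E_2)}=\frac{1+m_1m_2+\bt^{-1}(m_1m_2-1)Y+iS\big(m_1e^{i(\theta-\theta_0)}+m_2e^{-i(\theta-\theta_0)}\big)}{2\big(1+iS\cos(\theta-\theta_0)\big)},
\end{equation}
and $m_1m_2=1$ at $\bt=0$. Hence $\av{(u^0)^k\varphi_x}=e^{i\xi y}H$, where $H$ is a holomorphic function of $(\bt,S,Y)$ for $|S|<1$ and small $\bt$.

The shift $y\mapsto y-i\pi/\bt$ changes the signs of $E_1,E_2$, as does $\theta\mapsto\theta+\pi$. It therefore multiplies $H$ by $(-1)^q$. In the strip $-\pi/\bt\le\im y\le0$, the set $\{|S|\ge1\}$ lies inside the disc of radius $2$ about $-i\pi/(2\bt)$. Cauchy's theorem gives \eqref{Mm} with
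\[
m(\bt):=-\oint_{|z|=2}e^{i\xi z}H\,dz,
\]
where $S,Y$ are given by \eqref{inner}. This is holomorphic near $\bt=0$.

It remains to prove that $M\not\equiv0$. With $X=\bt y$ and $\varsigma:=-\xi/\bt$,
\begin{equation}\label{MX}
\bt M=\int_\R e^{-i\varsigma X}H\,dX .
\end{equation}
We continue this integral in $\varsigma$, keeping $X$ real. Let $|\varsigma|\ge k$.
\begin{itemize}
\item If $k$ is odd, then $k\ge5$ and $\bt=3/\varsigma$. So $|\bt|\le\frac35$ and $|\ka|=2$.
\item If $k$ is even, then $\bt=\sqrt3\,\varsigma^{-1}(1+\varsigma^{-2})^{-1/2}$. So $|\bt|^2\le\frac15$ and $|\ka|^2\ge\frac{14}5$.
\end{itemize}
In both cases $0<|\bt|<1$ and $|\ka|>1+|\bt|$. Thus $|S|<1$ and $i\ka+p_j\ne0$. By \eqref{u0} and \eqref{ratio}, $H$ is holomorphic in $\varsigma$ on this region, and it is $O(e^{-k|X|})$ locally uniformly in $\varsigma$.

As $X\to-\infty$, the leading term of $u^0$ is $2i(p_1^2E_1+p_2^2E_2)$ for KdV and $-2i(p_1E_1+p_2E_2)$ for mKdV. That of $\varphi_x$ is $e^{i(q\theta+\xi y)}$ times $i\ka$ or $-\ka^2$, respectively. Since $q\equiv k$ modulo $2$, exactly one monomial of degree $k$ in $E_1,E_2$ contributes to the mean in $\theta$. As $\bt$, $p_1$, $p_2$ and $\ka$ are nonzero,
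\[
H=H_0(\varsigma)e^{kX}+O(e^{(k+1)X}),\qquad H_0(\varsigma)\ne0 .
\]
The integral \eqref{MX} therefore continues analytically along the half-line $[k,\infty)$, and then along the arc $\varsigma=ke^{-i\phi}$, $0\le\phi<\pi/2$. At the end of the arc it equals $H_0/(k-i\varsigma)+O(1)$, which is unbounded. So $M\not\equiv0$.
\end{proof}

From now on, $J$ is the order of vanishing of $m$ at $\bt=0$. It depends only on $k$ and $P_0$.

\begin{prop}\label{nonzero}
If $P_0\in\mathcal P$, then $\partial_\sigma\Delta_j(P_0)\ne0$ for some $j\le J$.
\end{prop}

\begin{proof}
The function $u^0$ is a convergent series in $(S,Y)$ with all the properties in Lemma \ref{formal}, so it is the sum of the formal solution. Its coordinates $Z$ thus satisfy $|Z-Z^N|\le CS_*\rho^N$. Hence $Z-Z^N$ is the solution of \eqref{fix} at $P_0$, for some $d=O(\bt^{N+1})$.

Keep this $d$ fixed, and solve \eqref{fix} for $P=P_0+(0,\sigma,0)$ on the line that defines $\Delta$. Denote by a dot the derivative at $\sigma=0$ of the resulting solution. This derivative decays exponentially, and its jump at $s=0$ is $O(|\partial_\sigma\Delta|)$ in $\mathcal X$. For $s\ne0$, \eqref{sd} gives
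\[
\dot W=\dot u_{xx}+\big(\ga+f_{P_0}'(u^0)\big)\dot u+\Phi(0)(u^0)^k,\qquad \dot W_x=\omega\dot u_\theta .
\]
Since $\partial_t=\ga\partial_x-\omega\partial_\theta$, these relations and \eqref{adj} imply
\[
\frac d{ds}\av{\varphi\dot W-\varphi_x\dot u_x+\varphi_{xx}\dot u}=\Phi(0)\av{(u^0)^k\varphi_x}.
\]
Integrate over the two half-lines. By Cauchy's theorem, the right side gives $\Phi(0)M(\bt)$. On this line, $\varphi$ and its derivatives are $O(e^{\pi\xi/(2\bt)})$. Using \eqref{Mm}, we obtain
\[
|m(\bt)|\le C|\partial_\sigma\Delta(P_0,\bt,d)| .
\]
By Cauchy's estimates, the expansion of Lemma \ref{exp} can be differentiated in $\sigma$. If all the $\partial_\sigma\Delta_j(P_0)$ were zero, we would get $m(\bt)=O(\bt^{J+1})$, contrary to the definition of $J$.
\end{proof}

\section{Proof of the Main Theorem}\label{S6}

Theorem \ref{MT} follows from the next statement.

\begin{thm}[Classification]\label{T1}
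Let $f$ be real analytic near $0$, with $f(0)=f'(0)=0$. If $f_3\le0$, then $\mathcal V(f)$ is empty. If $f_3>0$, then $\mathcal V(f)\subset(-\infty,v_*]$, where $v_*=-2f_2^2/(3f_3)$, and the following alternative holds.
\begin{enumerate}
\item If $f(u)=f_2u^2+f_3u^3$, then $\mathcal V(f)$ contains $(-\infty,v_*)$.
\item Otherwise, $\mathcal V(f)$ has finitely many points in each compact subset of $(-\infty,v_*)$. If moreover $f_2=0$, it has finitely many points in each bounded set.
\end{enumerate}
\end{thm}

\begin{proof}
The first two assertions follow from Proposition \ref{sign}, and (1) follows from Lemma \ref{Gardner}. To prove (2), write $f$ as in \eqref{Phi}.

\emph{Step 1. The curve of rescaled equations.} We parametrize the nonlinearities \eqref{scal} with $g=2$. If $f_2\ne0$, set
\[
\la=\frac{2f_2(1+c^2)}{3f_3c},\qquad \al^2=\frac{2f_2^2}{9f_3}\Big(1+\frac1{c^2}\Big),\qquad \sigma=\frac{3c\la^{k-2}}{f_2},\qquad c\in\C\setminus\{0\}.
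\]
If $f_2=0$, set
\[
c=0,\qquad \al^2=\frac{f_3\la^2}2,\qquad \sigma=\frac{2\la^{k-3}}{f_3},\qquad \la\in\C .
\]
Denote the free parameter, $c$ or $\la$, by $\varpi$. In both cases we obtain a holomorphic curve $P(\varpi)$ such that
\[
f_{P(\varpi)}(u)=\frac{f(\la u)}{\al^2\la}\qquad(\la\neq0).
\]
The map $\varpi\mapsto-3\al^2$ is a homeomorphism from $(0,\infty)$ onto $(-\infty,v_*)$. The curve passes through one of the points $P_0$ of Section \ref{S5}: the KdV point at $\varpi_0=-i$ if $f_2\neq0$, and the mKdV point at $\varpi_0=0$ if $f_2=0$. Along the curve, $\sigma$ is not identically zero.

Fix a compact interval $I\subset(0,\infty)$; when $f_2=0$ we allow $I\subset[0,\infty)$. Choose a connected open set $\Omega$ containing $I$ and $\varpi_0$, relatively compact in the domain of the curve. Choose $\mathcal P$ containing $P(\bar\Omega)$. With $J$ as in Section \ref{S5}, let $\Delta_0,\dots,\Delta_J$ be given by Lemma \ref{exp}.

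\emph{Step 2. The obstruction is nontrivial on the curve.} By Corollary \ref{zero}, $\Delta_j=\sigma\tilde\Delta_j$ with $\tilde\Delta_j$ holomorphic on $\mathcal P$. By Proposition \ref{nonzero}, some $\tilde\Delta_j(P_0)$ is nonzero. Hence the functions $\Delta_j\circ P$ do not all vanish identically on $\Omega$. Let $j_*\le J$ be the first index such that $\Delta_{j_*}\circ P\not\equiv0$. Since $\Omega$ is connected, this function has finitely many zeros in $I$.

\emph{Step 3. Conclusion.} Let $v\in\mathcal V(f)$ correspond to $\varpi\in I$. By Sections \ref{S2} and \ref{S3}, the associated breathers have rescaled nonlinearities $f_{P(\varpi_n)}$ and parameters $\bt_n>0$, where $\varpi_n\to\varpi$ and $\bt_n\to0$. The terms with $j<j_*$ in \eqref{necc} vanish, so Proposition \ref{nec} gives
\[
\Delta_{j_*}(P(\varpi_n))=O(\bt_n).
\]
Therefore $\varpi$ is one of the finitely many zeros of $\Delta_{j_*}\circ P$ in $I$. This proves (2).
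\end{proof}

\end{document}
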